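# The dynamical $\Phi^4_3$ model on manifolds of exponential volume growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dynamical $\Phi^4_3$ model is globally well posed on every Riemannian 3-manifold of bounded geometry, hyperbolic space included. The mass and the coupling are arbitrary, and the initial datum may grow arbitrarily fast at infinity. The main estimate says that boundary values at distance $R$ affect the solution at time $t$ by at most a random multiple of $e^{-cR^2/t}$. We deduce that the model defines a Feller process, that it is exponentially ergodic when the mass is large, and that its construction extends to manifolds whose curvature grows at most quadratically.

## 1. Introduction

The dynamical $\Phi^4_3$ model is the Langevin equation of the simplest interacting Euclidean field in dimension three, and has been the main test case for the theory of singular stochastic PDEs. On the torus, local solutions were constructed in [13, 4] and global ones in [19]. The theory was later extended to $\mathbb R^3$ [12, 18, 9] and to closed manifolds [15, 2]. Less singular equations have been solved on doubling spaces [1] and on rough metric measure spaces [5]. Our aim is to treat noncompact manifolds whose volume grows exponentially, or faster.

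On $\mathbb R^3$, Gubinelli and Hofmanová [12] proved well-posedness for Hölder perturbations of the free field. Duch, Hairer, Yi and Zhao [9] allowed distributional data of slow algebraic growth, and obtained a Feller process which is exponentially ergodic at weak coupling; see also [24]. Their uniqueness proof uses the linear equation solved by the difference of two solutions. On a unit ball at distance $R$ from the origin, the norm of its potential is at most a power of $\log R$, and the resulting amplification is absorbed by the time-dependent weights of Hairer and Labbé [14].

In hyperbolic space there are about $e^{2R}$ disjoint unit balls within distance $R$, and the same norms grow like a power of $R$. The deterministic estimates then allow an amplification $\exp(R^k)$ with $k$ large, whereas the heat kernel only supplies $\exp(-R^2)$. A priori bounds such as those of [18] are local and do not see this difficulty. The problem is uniqueness: do the noise and the initial datum determine the solution, or can something come in from infinity? As far as we know, this was open on all manifolds of exponential growth.

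Let $M$ be a complete connected Riemannian 3-manifold and $\xi$ a white noise on $\mathbb R\times M$. Fix a smooth radial function $\vartheta$ on $\mathbb R^3$, supported in the unit ball and with integral one, and put $\xi_\varepsilon(t,x)=\int\varepsilon^{-3}\vartheta(d(x,y)/\varepsilon)\,\xi(t,dy)$. With $\mathcal L=\partial_t-\Delta$, $m\in\mathbb R$ and $\sigma\in[0,1]$, consider

$$(\mathcal L+m)\phi=-\phi^3+C_\varepsilon\phi+\sqrt2\,\sigma\xi_\varepsilon,\qquad C_\varepsilon=c_1\sigma^2\varepsilon^{-1}-c_2\sigma^4\log(1/\varepsilon),\tag{1.1}$$

where $c_1,c_2$ are the constants used in $\mathbb R^3$. Any coupling constant can be reduced to this form by rescaling the field and the metric.

Suppose first that $M$ has bounded geometry. We show that two solutions in a ball of radius $R$ with the same initial datum, and with no boundary condition at all, satisfy near its centre

$$|\phi-\phi'|(t,x)\le\Sigma\,e^{CT-cR^2/t},\qquad 0<t\le T,$$

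where the moments of $\Sigma$ are bounded uniformly in $\varepsilon$ (Theorem 5.1). It follows that the limit equation has a unique global solution for every initial datum of local regularity $-3/5$. All approximations converge to this solution, in whatever order the two cutoffs are removed (Theorem 6.1). For large $m$ there is a unique invariant measure, which is invariant under isometries and has exponentially decaying correlations (Corollary 6.2). To our knowledge, the Gaussian bound and the absence of growth conditions are new also on $\mathbb R^3$; for a propagation estimate in the plane, see [3].

We then allow the curvature to grow quadratically, so that balls may have volume $e^{cR^2}$ (Theorem 7.1). The exponent two cannot be increased, already when $\sigma=0$.

The proof follows the difference of two solutions backwards in time along a chain of parabolic cubes, each small enough for the noise to be weak in it. At every step, either the chain moves straight down in time and loses a bounded factor, or it moves within the cube and gains a factor. Independence in time and a counting argument, of the kind used for greedy lattice animals [8], show that no chain meets many exceptionally small cubes. The use of independence in time to control the linearised equation goes back to [17, 9]. For the local theory we use a variant of the transformation of Jagannath and Perkowski [16], in which the exponent solves a backward heat equation. This puts the equation in divergence form.

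Sections 2 and 3 introduce the limit equation and construct its coefficients. Section 4 contains the deterministic estimates and Section 5 the propagation theorems. Well-posedness is proved in Section 6 and extended to unbounded curvature in Section 7. Section 8 lists some open questions.

## 2. Preliminaries and Definitions

If the metric $g$ is replaced by $L^2g$ and $\phi$ by $L^{-1}\phi(L^{-2}t,\cdot)$, then (1.1) keeps its form, with parameters

$$L\varepsilon,\qquad L^{-1/2}\sigma,\qquad L^{-2}(m+c_2\sigma^4\log L).\tag{2.1}$$

Until Section 7, $M$ has bounded geometry: the injectivity radius is positive and all covariant derivatives of the curvature are bounded. By (2.1) we may assume that the injectivity radius is at least $10$. Implicit constants depend on $M$ only through these bounds, so they are uniform over the metrics $r^{-2}g$, $r\le1$.

Let $P_\tau=e^{\tau\Delta}$, with kernel $p_\tau$. For $\tau\le1$ we have the Gaussian bounds (see [6])

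$$|\partial_\tau^i\nabla^jp_\tau(x,y)|\lesssim\tau^{-(3+2i+j)/2}e^{-d(x,y)^2/C\tau}.$$

By the usual parametrix construction, $p_\tau$ differs from $(4\pi\tau)^{-3/2}e^{-d^2/4\tau}$ by $O(\tau^{-1/2}e^{-d^2/C\tau})$.

We fix once and for all

$$\kappa=\tfrac1{100},\qquad\alpha=\tfrac{11}{20},\qquad\beta=-\tfrac12-\kappa,\qquad\gamma=\tfrac35 .$$

Let $\|\cdot\|_0$ be the supremum norm. For $0<s<1$, $\mathcal C^s$ is the Hölder space, with norm $\|\cdot\|_s$ and seminorm $[\cdot]_s$. For $s<0$, $\mathcal C^s$ is the Besov space with norm $\|f\|_s=\sup_{\tau\le1}\tau^{-s/2}\|P_\tau f\|_0$. These spaces agree with those defined in normal charts [23, Ch. 7]. Hence $C^2$ functions multiply $\mathcal C^s$ for $s>-2$, the divergence lowers regularity by one, and for $\tau\le 1$

$$\|P_\tau f\|_{s'}\lesssim\tau^{(s-s')/2}\|f\|_s\quad(s\le s'),\qquad\|P_\tau f-f\|_0\lesssim\tau^{\alpha/2}\|f\|_\alpha,\tag{2.2}$$

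$$\|fh\|_s\lesssim\|f\|_{s'}\|h\|_s\quad(-s'<s<0),\qquad\|\operatorname{div}(f\nabla h)\|_{-1-\kappa}\lesssim\|f\|_\alpha[h]_{1-\kappa}.\tag{2.3}$$

For $z=(t,x)$ and $z'=(t',x')$ we write $|z-z'|=|t-t'|^{1/2}+d(x,x')$ and $Q_r(z)=[t-r^2,t]\times\overline B(x,r)$.

Fix a large $\mu$, let $K$ be the kernel of $(\mathcal L+\mu)^{-1}$, and let $K^*$ be its transpose. For $\varepsilon>0$ define

$$Z=\sqrt2\,\sigma K\xi_\varepsilon,\quad a=\mathbb EZ^2,\quad Z_2=Z^2-a,\quad Z_3=Z^3-3aZ,\quad X=KZ_3,\quad Y=K^*Z_2 .$$

Thus $(\partial_t+\Delta)Y=\mu Y-Z_2$. Write $C_\varepsilon=3a-9b+\nu$, where $9b=c_2\sigma^4\log(1/\varepsilon)$ and $\nu=c_1\sigma^2\varepsilon^{-1}-3a$, and put

$$U=|\nabla Y|^2-b,\qquad V=YZ_2-b,\qquad W=XZ_2-3bZ+\tfrac13\nu Z .$$

We substitute

$$\phi=Z-X+\psi,\qquad\psi=e^{3Y}v.\tag{2.4}$$

The first substitution turns (1.1) into

$$(\mathcal L+m+3Z_2+9b)\psi=3W+9bX+\nu(\psi-X)+(\mu-m)(Z-X)-3Z(\psi-X)^2-(\psi-X)^3 .$$

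After the second, the left side becomes $e^{3Y}[(\mathcal L+m)v-6\operatorname{div}(v\nabla Y)-9Uv+3\mu Yv]$. Hence (1.1) is equivalent to

$$(\mathcal L+m)v=\mathcal F_\varepsilon(v):=6\operatorname{div}(v\nabla Y)-e^{6Y}v^3+A_2v^2+A_1v+A_0,\tag{2.5}$$

where

$$A_2=3e^{3Y}(X-Z),\qquad A_1=9U-3\mu Y+\nu+6XZ-3X^2,$$

$$A_0=e^{-3Y}\big(3W+9bX-3X^2Z+X^3-\nu X+(\mu-m)(Z-X)\big).$$

By Corollary 3.4 below these coefficients have limits as $\varepsilon\to0$, which give a meaning to (2.4) and (2.5) for $\varepsilon=0$. Set

$$\|v\|_{(T)}=\sup_{0<t\le T}\big(t^{\gamma/2}\|v(t)\|_0+t^{(\gamma+\alpha)/2}\|v(t)\|_\alpha\big).$$

**Definition 2.1.** Let $\varepsilon\in[0,1]$ and let $O\subset M$ be open. We call $\phi$ a *solution* in $(0,T]\times O$ if the function $v$ in (2.4) is continuous, is locally bounded in time with values in $\mathcal C^\alpha_{\rm loc}(O)$, and satisfies (2.5) in the sense of distributions. It has *initial datum* $\phi_0\in\mathcal C^{-\gamma}_{\rm loc}(O)$ if $\|\chi v\|_{(T)}<\infty$ for all $\chi\in C_c^\infty(O)$ and, as $t\to0$,

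$$v(t)\to v_0:=e^{-3Y(0)}(\phi_0-Z(0)+X(0))\quad\text{in }\mathcal D'(O).$$

For $\varepsilon>0$, by interior parabolic regularity, this just means that $\phi$ is a continuous solution of (1.1), that $t^{\gamma/2}\phi$ is bounded near $t=0$ on compact sets, and that $\phi(t)\to\phi_0$ in $\mathcal D'(O)$.

## 3. The stochastic data

The computations of this section are close to those of [13, 20, 2]. We need them uniformly over $M$, and for the backward field $Y$.

Since $\mu$ is large, all kernels decay exponentially at a rate which dominates the volume growth, so we record only their singularities. Let $K_\varepsilon$ be the composition of $K$ with the mollifier, and let $G(z,z')=2\sigma^2\int K_\varepsilon(z,u)K_\varepsilon(z',u)\,du$ be the covariance of $Z$. The Gaussian bounds give $|K_\varepsilon(z,u)|\lesssim(|z-u|+\varepsilon)^{-3}$. They also show that $G$, $K$ and $\nabla K$ are bounded by $|z-u|^{-e}$ with $e=1,3,4$ respectively, and that their increments are bounded by

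$$|z-z'|^s\big(|z-u|^{-e-s}+|z'-u|^{-e-s}\big),\qquad0\le s<1.\tag{3.1}$$

Below, $\theta>0$ is arbitrarily small and may change from line to line. The parabolic dimension is $5$. So, if $e_i<5$ and $e=e_1+e_2+e_3$,

$$\iint|z-u|^{-e_1}|u-u'|^{-e_2}|u'-z'|^{-e_3}\,du\,du'\lesssim\begin{cases}1,&e<10,\\|z-z'|^{10-e-\theta},&e\ge10.\end{cases}\tag{3.2}$$

Put $b^-=2\int K(z,u)G(z,u)^2du$ and $b^+=2\int K^*(z,u)G(z,u)^2du=\mathbb E[YZ_2]$.

**Lemma 3.1.** *The functions $\nu$ and $b^\pm-b$ are bounded, and converge uniformly on $M$ as $\varepsilon\to0$.*

*Proof.* In $\mathbb R^3$ this is the definition of $c_1$ and $c_2$. In general we use normal coordinates at $x$, and mark Euclidean kernels with a superscript $0$. The metric and the volume element are Euclidean up to second order. Therefore, for $z'$ and $u$ near $z$,

$$|K_\varepsilon-K^0_\varepsilon|(z',u)\lesssim(|z-u|+|z'-u|+\varepsilon)^2(|z'-u|+\varepsilon)^{-3}.$$

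The integrands defining $G(z,z')$ and $G^0(z,z')$ thus differ by at most a multiple of $|z-u|^{-1}|z'-u|^{-3}+|z-u|^{-3}|z'-u|^{-1}$. Hence $G-G^0$ is bounded and converges uniformly; on the diagonal this is the claim for $\nu$. It follows that $|KG^2-K^0(G^0)^2|\lesssim|z-u|^{-4}$, which is integrable, and likewise for $K^*$. Away from $u=z$ the integrands converge uniformly. ∎

Given $\chi\in C_c^\infty(M)$, write

$$\bar X=\chi X,\quad\bar Y=\chi Y,\quad\bar Z=\chi Z,\quad\bar Z_2=\chi Z_2,\quad\bar V=\chi^2V,\quad\bar W=\chi^2W,$$

and consider the commutators

$$R^1_\tau=P_\tau(\bar X\bar Z)-\bar XP_\tau\bar Z,\qquad R^2_\tau=P_\tau\bar W-\bar XP_\tau\bar Z_2,\qquad R^3_\tau=P_\tau\bar V-\bar YP_\tau\bar Z_2 .$$

For a compact interval $I$, let $N=N_\varepsilon(\chi,I)$ be $1$, plus the $\frac14$-Hölder norm of $\bar Y\colon I\to L^\infty$, plus the supremum over $t\in I$ and dyadic $\tau\le1$ of

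$$\|\bar Z\|_\beta+\|\bar Z_2\|_{-1-\kappa}+\|\bar X\|_{\frac12-\kappa}+\|\bar Y\|_{1-\kappa}+\|\chi U\|_\beta+\tau^{\kappa/2}\big(\|R^1_\tau\|_0+\|R^3_\tau\|_0\big)+\tau^{-\beta/2}\|R^2_\tau\|_0 .$$

**Proposition 3.2.** *The objects above are continuous in time and converge in probability, in these norms, as $\varepsilon\to0$. Moreover*

$$\mathbb P(N>\lambda)\le C\exp(-c\lambda^{2/5}),$$

*uniformly for $\varepsilon,\sigma\in[0,1]$, $|I|\le2$, and $\chi$ supported in a ball of radius $4$ with bounded $C^2$ norm.*

*Proof.* All variables lie in the Wiener chaoses of order at most five. By hypercontractivity and Kolmogorov's criterion, it is enough to prove second moment bounds with $\theta$ in place of $\kappa$, together with Hölder bounds on increments whose constants may be negative powers of $\tau$. Indeed, after interpolating the two, the supremum over $(t,x)$ costs an arbitrarily small power of $\tau$, and we get $\|N\|_{L^p}\lesssim p^{5/2}$. When $x$ is far from the support of $\chi$, all bounds carry a Gaussian factor.

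*Step 1.* Let $\varphi=\chi\,p_\tau(x,\cdot)$, let $\diamond$ denote the Wick product, and put $Z_0=1$, $Z_1=Z$. The time is fixed and omitted. Symmetrisation decreases the norm of a chaos kernel, so for $H(y)$ in a fixed chaos and $k\le2$,

$$\mathbb E\Big|\int\varphi(y)\,H(y)\diamond Z_k(y)\,dy\Big|^2\lesssim\iint|\varphi(y)\varphi(y')|\,\frac{|\mathbb E[H(y)H(y')]|}{d(y,y')^{k}}\,dy\,dy'.\tag{3.3}$$

This is $O(\tau^{s-k/2})$ if $\|H(y)\|_{L^2}\lesssim d(x,y)^s$ with $s>-3/2$. The same holds if the covariance of $H$ is $O(d(y,y')^{2s})$ with $k-2s<3$. Taking $H=1$ gives the bounds for $Z$ and $Z_2$. By (3.1) and (3.2), $X$ and $Y$ are bounded in $L^2$ and

$$\|X(z)-X(z')\|_{L^2}\lesssim|z-z'|^{1/2-\theta},\qquad\|Y(z)-Y(z')\|_{L^2}\lesssim|z-z'|^{1-\theta}.\tag{3.4}$$

*Step 2.* Up to its counterterm, each commutator equals $\int\varphi(y)(\bar F(y)-\bar F(x))Z_k(y)\,dy$, with $F=X$ or $Y$. By the product formula, $F(x)Z_k(y)$ is a linear combination of the terms $\Gamma^F_j(x,y)\diamond Z_{k-j}(y)$, $0\le j\le k$, where

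$$\Gamma^X_j(x,y)=\int K(x,u)G(y,u)^jZ_{3-j}(u)\,du,\qquad\Gamma^Y_j(x,y)=\int K^*(x,u)G(y,u)^jZ_{2-j}(u)\,du .$$

The terms with $j=0$ are covered by (3.3) and (3.4). For the others let $d=d(x,y)$. For $0<s\le1$ we have

$$|K(x,u)G(y,u)^j|\lesssim d^{-s}\big(|x-u|^{-3-j+s}+|y-u|^{-3-j+s}\big).$$

Together with (3.1) and (3.2), this gives

$$\|\Gamma_1^X(x,y)\|_{L^2}\lesssim d^{-\theta},\qquad\|\Gamma_2^X(x,y)\|_{L^2}\lesssim d^{-1/2-\theta},\qquad|\Gamma^Y_2(x,y)|\lesssim d^{-\theta},$$

$$\|\chi(y)\Gamma_1^Y(y,y)-\chi(x)\Gamma_1^Y(x,y)\|_{L^2}\lesssim d^{1/2-\theta}.$$

Also by (3.2), the covariance of $\Gamma_1^X(y,y)$ is $O(d(y,y')^{-\theta})$.

Two diagonal terms remain, and they carry the counterterms. In $R^3$ the term is $b^+-b$, which is bounded. In $R^2$ it is

$$6\int K(y,u)G(y,u)^2\big(Z(u)-Z(y)\big)\,du+\big(3b^--3b+\tfrac13\nu\big)Z(y).$$

By (3.1), the covariance of $Z(u)-Z(y)$ and $Z(u')-Z(y')$ is bounded by $|y-u|^\theta|y'-u'|^\theta$ times the sum of the four singularities $|w-w'|^{-1-2\theta}$, with $w\in\{y,u\}$ and $w'\in\{y',u'\}$. So this term has covariance $O(d(y,y')^{-1-\theta})$. Now (3.3) shows that $R^1_\tau$ and $R^3_\tau$ have second moment $O(\tau^{-\theta})$, and that $R^2_\tau$ has second moment $O(\tau^{-1/2-\theta})$.

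*Step 3.* By (3.2), the component of $U$ in the fourth chaos has covariance $O(|z-z'|^{-\theta})$. The covariance of the component in the second chaos is bounded by

$$\int\big(|z-u|\,|z-u'|\,|z'-w|\,|z'-w'|\big)^{-4}\,q_1q_2\;du\,du'\,dw\,dw',$$

where $q_1=(|u-u'||w-w'|)^{-1}$ and $q_2=(|u-w||u'-w'|)^{-1}$. We use $q_1q_2\le\zeta q_1^2+\zeta^{-1}q_2^2$ with $\zeta=(|z-u||z'-w|)^{1/4}$. Each resulting integral is a product of two integrals of the form (3.2), and the total is $O(|z-z'|^{-1/2-\theta})$. Finally, the equation for $Y$ and stationarity give

$$\mathbb EU=b^+-b+\operatorname{div}\mathbb E[Y\nabla Y]-\mu\mathbb EY^2,$$

and $\mathbb E[Y\nabla Y]$ is bounded in $\mathcal C^{1/2}$ by (3.1) and (3.2).

*Step 4.* Increments in $x$ are controlled by the smoothness of $p_\tau$ and by (3.4). To compare $\varepsilon$ with $0$, or the time $t$ with $t+h$, we telescope the chaos kernels, so that only one factor is a difference. In the bounds above, one covariance then gains a factor $\varepsilon^{\theta'}$ or $h^{\theta'/2}$, while its singularity increases by $\theta'$ and is possibly shifted in time. For $\theta'$ much smaller than $\theta$ all integrals still converge. The shifts are harmless, because (3.2) is invariant under them and its right side is only used through $|z-z'|\ge d(x,x')$. The deterministic terms converge by Lemma 3.1. ∎

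The two products in $A_0$ which are not covered by (2.3) are handled by the semigroup argument of Otto and Weber [21].

**Lemma 3.3.** *Let $f\colon\mathbb R\to\mathbb R$ be bounded together with its first three derivatives. Then, on $I$,*

$$\|f(\bar Y)\bar W-b\chi^2f'(\bar Y)\bar X\|_{-1-\kappa}\lesssim_fN^4,\qquad\|\bar X^2\bar Z\|_\beta\lesssim N^3,$$

*and both distributions are locally Lipschitz functions of the objects in Proposition 3.2.*

*Proof.* Subscripts $x,y$ denote values at points, and $f_x=f(\bar Y_x)$, $f'_x=f'(\bar Y_x)$. The two expressions are the diagonal values $F_x(x)$ of

$$F_x=f_x\bar W+f'_x\bar X_x(\bar V-\bar Y_x\bar Z_2)\qquad\text{and}\qquad F_x=2\bar X_x\,\bar X\bar Z-\bar X_x^2\bar Z .$$

Let $\delta X=\bar X_y-\bar X_x$ and $\delta Y=\bar Y_y-\bar Y_x$. Then $P_\tau(F_y-F_x)(y)$ equals, respectively,

$$(f_y-f_x)R^2_\tau+(f'_y\bar X_y-f'_x\bar X_x)R^3_\tau+\big[(f_y-f_x-f'_x\delta Y)\bar X_y+f'_x\,\delta Y\delta X\big]P_\tau\bar Z_2$$

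and $2\,\delta X\,R^1_\tau+(\delta X)^2P_\tau\bar Z$, all evaluated at $y$. Their integrals against $p_\tau(x,y)\,dy$ are $O(\tau^{1/5})$, with a factor $N^4$ or $N^3$.

Put $\tau_j=2^{-j}$ and $\Theta_j(x)=P_{\tau_j}F_x(x)$. These integrals, for $\tau=\tau_{j+1}$, are the values of $P_{\tau_{j+1}}\Theta_{j+1}-\Theta_j$. So $P_{\tau_i}$ applied to the diagonal is

$$\Theta_i+\sum_{j\ge i}P_{\tau_i-\tau_j}\big(P_{\tau_{j+1}}\Theta_{j+1}-\Theta_j\big).$$

The series is bounded, and $\Theta_i$ obeys the claimed bounds by the definition of $N$. Differences are estimated in the same way. ∎

Taking $f(y)=e^{-3y}$ on the range of $\bar Y$ and using (2.3), we obtain the following.

**Corollary 3.4.** *As $\varepsilon\to0$, the fields $Y$, $A_2$, $A_1$, $A_0$ converge in probability, locally uniformly in time, in $\mathcal C^{1-\kappa}_{\rm loc}$, $\mathcal C^\beta_{\rm loc}$, $\mathcal C^\beta_{\rm loc}$, $\mathcal C^{-1-\kappa}_{\rm loc}$ respectively.*

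We call a sequence $\varepsilon_n\to0$ *admissible* if the convergence in Proposition 3.2 holds almost surely along it, for the countably many pairs $(\chi,I)$ that we use. Every sequence tending to $0$ has an admissible subsequence, and $\varepsilon_n\equiv0$ is admissible.

## 4. Local estimates

This section is deterministic. We shall use the identity

$$(\mathcal L+m)(\chi w)=\chi(\mathcal L+m)w-2\operatorname{div}(w\nabla\chi)+w\Delta\chi.\tag{4.1}$$

### 4.1. Initial data

Let $\mathcal If(t)=\int_0^te^{-m(t-t')}P_{t-t'}f(t')\,dt'$. By (2.2), if $\|f(t)\|_{-s}\le t^{-e}$ with $e<1$ and $s+\alpha<2$, then $\|\mathcal If\|_{(T)}\lesssim T^{1-s/2-e+\gamma/2}$ for $T\le1$. By (2.3), the first three terms of $\mathcal F_\varepsilon$ correspond to

$$(s,e)=\big(1+\kappa,\tfrac{\gamma+\alpha}2\big),\qquad\big(0,\tfrac{3\gamma}2\big),\qquad\big(\tfrac12+\kappa,\gamma+\tfrac\alpha2\big).$$

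The remaining terms, and the last two in (4.1), are better. In all cases the exponent of $T$ exceeds $1/6$. Hence, for $\chi\in C_c^\infty(M)$,

$$\|\mathcal I\chi(\mathcal F_\varepsilon(v)-\mathcal F_\varepsilon(v'))\|_{(T)}\le CT^{1/6}\big(1+\|v\|_{(T)}+\|v'\|_{(T)}\big)^2\|v-v'\|_{(T)},\tag{4.2}$$

where $C$ depends on $m$, $\chi$ and the local norms of the coefficients. The map $v\mapsto\mathcal I\chi\mathcal F_\varepsilon(v)$ also depends continuously on the coefficients, uniformly on bounded sets.

**Lemma 4.1.** *Let $O'\Subset O$.*

(i) *If two solutions in $(0,T]\times O$ have the same initial datum, then their difference is $O(t^k)$ on $O'$ for every $k$.*

(ii) *Let $\phi$ be a solution in $(0,T]\times O$ with $\varepsilon=0$ and datum $\phi_0$. Let $(\varepsilon_n)$ be admissible and $\phi_{0,n}\to\phi_0$ in $\mathcal C^{-\gamma}_{\rm loc}$. Then for large $n$ there are solutions $\phi_n$ in $(0,T]\times O'$, with parameter $\varepsilon_n$ and datum $\phi_{0,n}$, such that $t^{\gamma/2}(v_n-v)\to0$ uniformly.*

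*Proof.* Let $\chi,\tilde\chi\in C_c^\infty(O)$, with $\chi=1$ on $O'$ and $\tilde\chi=1$ near the support of $\chi$. By (4.1), Duhamel's formula and (4.2), $\|\chi(v-v')\|_{(t)}\lesssim t^{1/6}\|\tilde\chi(v-v')\|_{(t)}$. Iterating with nested cutoffs gives (i).

For (ii) we take $v_n=\tilde\chi v+h$, where

$$h=e^{-mt}P_t\big(\chi(v_{0,n}-v_0)\big)+\mathcal I\chi\big(\mathcal F_{\varepsilon_n}(\tilde\chi v+h)-\mathcal F_0(\tilde\chi v)\big).$$

By (4.2), on a time interval independent of $n$ this equation has a solution whose norm tends to $0$. After that interval $\tilde\chi v$ is bounded in $\mathcal C^\alpha$, so finitely many further steps reach $T$. ∎

### 4.2. Interior estimates

When no centre is indicated, $Q_r=[-r^2,0]\times\overline B_r$.

**Lemma 4.2.** *Let $m\ge-1$. Let $w$ be continuous on $Q_1$ and bounded in time with values in $\mathcal C^\alpha(B_1)$, with $|w|\le1$. Suppose that for all $t$ and $r\le1$, the distribution $(\mathcal L+m)w(t)$ agrees in $B_r$ with one whose $\mathcal C^{-1-\kappa}$ norm is at most $H(1+\|w(t)\|_{\mathcal C^\alpha(B_r)})$. Then for $(t,x)\in Q_{1/2}$ and $0<\delta\le1/4$,*

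$$\|w(t)\|_{\mathcal C^\alpha(B_{1/2})}\le C(H),\qquad|w(t,x)-e^{-m\delta}w(t-\delta,x)|\le C(H)\delta^{\alpha/2}.$$

*Proof.* Let $S(r)=\sup_{t\ge-r^2}\|w(t)\|_{\mathcal C^\alpha(B_r)}$, and let $1/2\le r<r+h<1$. Apply (4.1) with a cutoff between $B_r$ and $B_{r+h}$, and then Duhamel's formula over a time $\tau\le h^2$. Since $(1-\kappa-\alpha)/2>1/5$, (2.2) gives

$$S(r)\lesssim\tau^{-\alpha/2}+\tau^{1/5}h^{-2}(1+H)\big(1+S(r+h)\big).$$

The choice $\tau=c(H)h^{10}$ yields $S(r)\le\frac12S(r+h)+C(H)h^{-3}$. By the standard iteration lemma [10, Ch. V, Lemma 3.1], $S(3/4)\le C(H)$. Duhamel's formula over a time $\delta$ and (2.2) then give the second bound. ∎

The first part of the next proposition is a manifold version of the bound of Moinat and Weber [18]. We prove it by rescaling at a point of almost maximal size, as in [22]; scaling arguments for singular equations also appear in [7].

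**Proposition 4.3.** *There is $C_0$, and for every $m_*\ge1$ there is $c(m_*)>0$, with the following property. Let $z=(t,x)$ and $N=N_\varepsilon(\chi,I)$, where $\chi=1$ on $B(x,2)$ and $I\supset[t-1,t]$. Suppose that*

$$r\le1,\qquad-1\le mr^2\le m_*,\qquad r^{1/10}N\le c(m_*).$$

*Let $\phi,\phi'$ be solutions in a region containing $Q_r(z)$, and put $\omega=\phi-\phi'$. Then*

(i) *$r|\psi|+r^{1+\alpha}[\psi]_\alpha\le C_0$ on $Q_{r/4}(z)$, where $\psi$ also has a modulus of continuity depending only on $r,m,N$; moreover $|\omega(z)|\le C_0/r$;*

(ii) *$r^\alpha[\omega]_\alpha\le C_0\max_{Q_r(z)}|\omega|$ on $Q_{r/8}(z)$;*

(iii) *for $0<\delta\le1/64$,*

$$|\omega(z)|\le2e^{-m\delta r^2}|\omega(t-\delta r^2,x)|+C_0\delta^{\alpha/2}\max_{Q_r(z)}|\omega| .$$

*Proof. Step 1.* Multiplying $v$ by $e^{3Y(z)}$ replaces $Y$ by $Y-Y(z)$ in all the exponentials of (2.5). If $c(m_*)$ is small, then $|Y-Y(z)|\le1/10$ on $Q_r(z)$. We may thus replace the exponentials by fixed functions with bounded derivatives, and extend the coefficients to $M$ by Lemma 3.3. Their norms are then $O(N^4)$, except for the part of $A_0$ containing $m$, which is $O(|m|N^2)$ in $\mathcal C^\beta$. The cubic coefficient $q$ lies in $[1/2,2]$ on the cube.

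Now pass to a scale $\ell\le r$: the metric becomes $\ell^{-2}g$, time is divided by $\ell^2$, and $v$ is multiplied by $\ell$. The coefficients become $\ell A_2$, $\ell^2A_1$, $\ell^3A_0$, and the mass becomes $m\ell^2\ge-1$. For $s<0$ the new $\mathcal C^s$ norm is at most $\ell^s$ times the old one. So, for $c(m_*)$ small, the rescaled coefficients satisfy

$$[Y]_{1-\kappa}+\|A_2\|_\beta+\|A_1\|_\beta+\|A_0\|_{-1-\kappa}\le(\ell/r)^{1/3}.\tag{4.3}$$

By (2.3), Lemma 4.2 applies to a bounded solution of such an equation, with $H$ depending only on its supremum. To check the hypothesis, extend $v$ from a ball to $M$ without increasing its norms.

*Step 2.* We work at scale $r$, so that the cube is $Q_1$. For $u=(s,y)\in Q_1$ let $\mathsf d(u)=\min(\sqrt{1+s},1-d(x,y))$. Let $S=\max\mathsf d|v|$, attained at $u$. We claim that $S$ is bounded by a constant.

Let $L\ge1$ be chosen below, and suppose $S\ge2L$. Then $\ell=L/|v(u)|\le\mathsf d(u)/2$, so $|v|\le2|v(u)|$ on $Q_\ell(u)$. Rescale this cube to $Q_1$. Now $|v|\le2L$, $|v(u)|=L$, and the left side of (4.3) is at most $(L/S)^{1/3}$. By Lemma 4.2, the $\mathcal C^\alpha$ norm of $v$ is at most $C(L)$ on $Q_{1/2}$.

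Let $\chi'\in C_c^\infty(B_{1/2})$ equal $1$ on $B_{1/4}$. Let $h$ solve $(\mathcal L+m)h=\chi'(\mathcal F_\varepsilon(v)+qv^3)$ with $h(-1/4)=0$. Then $|h|\le C(L)(L/S)^{1/3}$, which is at most $1$ when $S\ge S_0(L)$. In that case $\tilde v=v-h$ satisfies

$$(\mathcal L+m)\tilde v=-q(\tilde v+h)^3\quad\text{in }Q_{1/4}.$$

Hence $\mathcal L|\tilde v|\le-|\tilde v|^3/32$ where $|\tilde v|\ge8$. For a large constant $C$, the function

$$C\big(\tfrac1{16}+s\big)^{-1/2}+C\big(\tfrac1{16}-d^2\big)^{-1},$$

with $d$ the distance from the centre, is a supersolution which blows up on the parabolic boundary. So $|\tilde v(u)|\le C_1$, with $C_1$ independent of $L$. The choice $L=C_1+2$ gives a contradiction and proves the claim. Thus $v$ is bounded on $Q_{1/2}$, and (i) follows from Lemma 4.2.

*Step 3.* The difference $w=v-v'$ solves

$$(\mathcal L+m)w=6\operatorname{div}(w\nabla Y)+\big(A_1+A_2(v+v')-q(v^2+vv'+v'^2)\big)w .$$

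By (i), Lemma 4.2 applies to $w/\max|w|$ on $Q_{1/4}$, with a universal $H$. Since $\omega=e^{3(Y-Y(z))}w$, we obtain (ii) and (iii). ∎

## 5. Propagation Theorems

We prove the following two results. In both, $\varepsilon,\sigma\in[0,1]$ and $o\in M$ are arbitrary, and the constants do not depend on them.

**Theorem 5.1.** *Let $p\ge1$. There are $c,C>0$, depending only on $p$, $\vartheta$, an upper bound for $|m|$ and the bounds on the geometry, with the following property. For every $T\ge1$ there is a random variable $\Sigma$ with $\|\Sigma\|_{L^p}\le C$ such that, almost surely, for every $R\ge5$ and any two solutions in $(0,T]\times B(o,R)$ with the same initial datum,*

$$|\phi-\phi'|(t,x)\le\Sigma\,e^{CT-cR^2/t}\qquad\forall\,t\in(0,T],\ x\in B(o,1).$$

**Theorem 5.2.** *There is $m_0$ such that the following holds for $m\ge m_0$. For every $R\ge5$ there is a random variable $\Sigma$ with $\mathbb E\Sigma\le C(m)$ such that, almost surely, any two solutions in $(0,R]\times B(o,R)$ satisfy*

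$$|\phi-\phi'|(R,x)\le\Sigma\,e^{-R}\qquad\forall\,x\in B(o,1).$$

We first take $\varepsilon>0$. Fix $\delta\le1/64$ such that $2C_0\delta^{\alpha/2}\le e^{-2}$, and let $m_*=12/\delta$.

### 5.1. Good and bad blocks

Let $\mathcal Y$ be a maximal $1$-separated subset of $M$. To each $x$ assign a point $y(x)\in\mathcal Y$ with $d(x,y(x))<1$. For $y\in\mathcal Y$ choose a cutoff $\chi_y$ as in Proposition 3.2, equal to $1$ on $B(y,3)$.

The *slots* of level $k$ are the intervals $I_{k,j}=((j-1)4^{-k},j4^{-k}]$. A *block* is a triple $(k,j,y)$. The block of level $k$ of a point $(t,x)$ is the one with $t\in I_{k,j}$ and $y=y(x)$. Consider the event

$$E=\big\{2^{-k/10}N_\varepsilon(\chi_y,[j4^{-k}-2,\,j4^{-k}])\le c(m_*)\big\}.$$

It depends on the noise at all times, so we replace it by an event which is local in time. Let $\mathcal G$ be generated by the noise during $I_{k,j-1}\cup I_{k,j}$. We call the block *good* if $\mathbb P(E\mid\mathcal G)>0$, and *bad* otherwise. Three properties follow.

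(a) By Proposition 3.2, a block of level $k$ is bad with probability at most $\pi_k=C\exp(-c2^{k/25})$. In particular, almost surely only finitely many bad blocks, of all levels, meet a given bounded region.

(b) Blocks of level $k$ whose indices $j$ are distinct and of the same parity are independent.

(c) Let $r=2^{-k}$ satisfy $-1\le mr^2\le m_*$. Almost surely, if the block of level $k$ of $z=(t,x)$ is good, then the difference $\omega$ of any two solutions around $Q_r(z)$ satisfies $|\omega(z)|\le C_0/r$ and

$$|\omega(z)|\le\max\Big\{4e^{-m\delta r^2}|\omega(t-\delta r^2,x)|,\ e^{-2}\max_{Q_r(z)}|\omega|\Big\}.\tag{5.1}$$

To see (c), note that (1.1) in $Q_r(z)$ involves the noise only during $I_{k,j-1}\cup I_{k,j}$. By Fubini's theorem, on a good block the noise at all other times can be changed so that $E$ holds. This does not change the solutions of (1.1) in the cube, and Proposition 4.3 applies to them.

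A *chain* is a sequence $z_i=(t_i,x_i)\in(0,T]\times M$, $0\le i\le n$, with $x_0\in B(o,1)$, $t_{i+1}\le t_i$ and $d(x_i,x_{i+1})\le1$. Let $S_k$ be the number of slots of level $k$ which contain the time of some $z_i$ whose block of level $k$ is bad.

**Lemma 5.3.** *For every $\eta>0$ there is $k_*$ with the following property. For $T\ge1$ there is a random variable $\Xi\ge1$, with $\mathbb E\Xi\le C$, such that every chain which changes its position in space at most $J$ times satisfies*

$$S:=\sum_{k\ge k_*}S_k\le\eta\,(J+T+\log\Xi).$$

*Proof.* Fix $k$. A chain determines a *configuration*, consisting of:

- a path $y_0,\dots,y_J$ in $\mathcal Y$ with steps of length at most $3$;
- a set of $s=S_k$ slots;
- a monotone map from these slots to $\{0,\dots,J\}$, which selects a bad block in each of them.

There are at most $L^{J+1}$ paths, where $L$ depends only on the geometry, and at most $2^{J+s}$ monotone maps. The number $n_k$ of available slots is at most $2\cdot4^kT$. By (b), all blocks of a given configuration are bad with probability at most $\pi_k^{s/2}$.

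Let $\Xi_k$ be the sum of $(4L)^{-J}e^{k^2s}$ over all configurations, with any $J$ and $s$, whose blocks are all bad. By (a), for large $k$,

$$\mathbb E\Xi_k\le2L\big(1+2e^{k^2}\sqrt{\pi_k}\big)^{n_k}\le2Le^T .$$

Put $\Xi=1+e^{-T}\sum_{k\ge k_*}k^{-2}\Xi_k$. Then every chain satisfies

$$k^2S_k\le J\log(4L)+T+2\log k+\log\Xi .$$

Divide by $k^2$, sum over $k\ge k_*$, and take $k_*$ large. ∎

### 5.2. The backward chain

Apply Lemma 5.3 with $\eta=\delta/(13p)$. Fix a dyadic scale $\rho\le2^{-k_*}$ with $-1\le m\rho^2\le m_*$, and let $\omega=\phi-\phi'$.

We build a chain starting from $z_0=(t,x)$. Given $z_i$, let $r_i$ be the largest dyadic number such that $r_i\le\rho$, $r_i^2\le t_i/2$, and the corresponding block of $z_i$ is good. By (5.1), we can choose $z_{i+1}$ in one of two ways:

- a *descent*, where $z_{i+1}=(t_i-\delta r_i^2,x_i)$ and $|\omega(z_i)|\le4e^{-m\delta r_i^2}|\omega(z_{i+1})|$;
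- a *jump*, where $z_{i+1}\in Q_{r_i}(z_i)$ and $|\omega(z_i)|\le e^{-2}|\omega(z_{i+1})|$.

Let $J$ be the number of jumps among the first $n$ steps, and let $s_i=\min(\rho,\sqrt{t_i})$. We divide the descents into three classes, of sizes $D_0,D_1,D_2$.

In the first class $r_i=\rho$. Clearly $D_0\le t/(\delta\rho^2)$.

In the second class $r_i<\rho$ and $r_i^2>t_i/8$. Such a descent starts before time $2\rho^2$, and multiplies the time by at most $e^{-\delta/8}$. Hence

$$D_1\le\frac8\delta\log\frac{2\rho^2}{s_n^2},\qquad4^{D_1}\le C(\rho/s_n)^{23/\delta}.\tag{5.2}$$

For all other descents, the block of $z_i$ at scale $2r_i$ is bad. A slot of length $4r_i^2$ contains at most $5/\delta$ starting times of descents of length $\delta r_i^2$. So $D_2\le5S/\delta$.

The definition of $r_n$ also gives $r_n\ge2^{-S}s_n/3$. By Lemma 5.3,

$$(4e)^{D_2}2^S\le e^{13S/\delta}\le e^{J+T}\Xi^{1/p}.$$

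We multiply the inequalities along the chain and use $|\omega(z_n)|\le C_0/r_n$. As long as all cubes lie in the domain of the solutions, this gives

$$|\omega(z_0)|\le3C_0e^T\,\Xi^{1/p}\,s_n^{-1}\,4^{D_0+D_1}e^{-J-D_2}\exp\Big(-m\delta\sum_{\rm descents}r_i^2\Big).\tag{5.3}$$

*Proof of Theorem 5.1 for $\varepsilon>0$.* Let $\Lambda=2+46/\delta$. Fix a dyadic $\rho_*\le2^{-k_*}$ with $\Lambda\rho_*\le1$ and $|m|\rho_*^2\le1$, and take $\rho\le\rho_*$. Put $d_i=R/2-d(x,x_i)$, and stop at the first $n$ such that $d_n\le\Lambda s_n$.

Before stopping, a jump has length at most $s_i<d_i/\Lambda$, so that

$$d_{i+1}\ge(1-1/\Lambda)d_i\ge e^{-2/\Lambda}d_i .$$

The chain therefore stays in $B(x,R/2)$, and all cubes lie in $(0,T]\times B(o,R-1)$.

Suppose that the chain never stops. Then $D_0$ and, by (a), $D_2$ remain bounded. By (5.2) and Lemma 4.1(i), $|\omega(z_0)|\le C'e^{-2J}t_n$ with $C'$ independent of $n$. Either $J\to\infty$, or $D_1\to\infty$ and $t_n\to0$. In both cases $\omega(z_0)=0$.

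We may thus assume that the chain stops. Since $\Lambda\rho\le R/4$, it makes at least $R/(4\rho)$ jumps before $d_i\le R/4$ for the first time. At that moment $d_i\ge R/8\ge\Lambda\rho/2$. To reach $d_n\le\Lambda s_n$ it needs at least $\frac\Lambda2\log(\rho/2s_n)$ further jumps. Hence

$$e^{-J}\le Ce^{-R/4\rho}(s_n/\rho)^{1+23/\delta}.$$

The powers of $s_n$ in (5.2) and (5.3) cancel, and

$$|\omega(z_0)|\le Ce^{(1+|m|)T}\,\Xi^{1/p}\,\rho^{-1}\exp\Big(\frac{2t}{\delta\rho^2}-\frac R{4\rho}\Big).$$

If $16t/(\delta R)\le\rho_*$, choose $\rho\in[16t/\delta R,\,32t/\delta R)$. The last two factors are then at most $Ce^{-R/16\rho}\le Ce^{-\delta R^2/512t}$. Otherwise choose $\rho=\rho_*$; the right side is at most $Ce^{CT}\Xi^{1/p}$, and $R^2/t\le CT$. The theorem follows in both cases. ∎

*Proof of Theorem 5.2 for $\varepsilon>0$.* Take $p=1$ and $t=T=R$, and choose $\rho$ with $3\le m\delta\rho^2<12$. If $m_0$ is large, then $\rho\le\min(2^{-k_*},1/8)$. Stop at the first $n$ such that $t_n\le1$ or $d(o,x_n)\ge R-1$.

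All cubes lie in $[1/2,R]\times B(o,R-1/2)$, where $\omega$ is bounded. As above, the chain stops unless $\omega(z_0)=0$. Now $D_1=0$ and $s_n=\rho$, and each descent of the first class contributes a factor at most $4e^{-3}<e^{-1}$. So (5.3) gives

$$|\omega(z_0)|\le3C_0\rho^{-1}\Xi\,e^{R-n}.$$

Finally, $n\ge(R-2)/\rho\ge2R$. ∎

*The case $\varepsilon=0$.* Fix an admissible sequence of positive numbers $\varepsilon_n$, and let $\Sigma$ be the lower limit of the corresponding random variables. Its moments are bounded by Fatou's lemma. Both proofs used only a relatively compact ball in $B(o,R)$, and the second used only times $t\ge1/2$. On such a ball we approximate the two solutions by Lemma 4.1(ii), starting at time $0$ and at time $1/4$ respectively, and pass to the limit. ∎

## 6. Well-posedness

Let $\mathcal E$ be the closure of $C^\infty(M)$ in $\mathcal C^{-\gamma}_{\rm loc}(M)$. It is a Polish space, and $\mathcal C^\beta_{\rm loc}(M)$ embeds compactly in it.

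**Theorem 6.1.** *Let $M$ have bounded geometry, $m\in\mathbb R$ and $\sigma\in[0,1]$.*

(i) *Almost surely, for every $\phi_0\in\mathcal C^{-\gamma}_{\rm loc}(M)$ there is exactly one solution $\Phi(\phi_0)$ in $(0,\infty)\times M$ with $\varepsilon=0$ and initial datum $\phi_0$. It depends continuously on $\phi_0$.*

(ii) *Let $\varepsilon_n\to0$, $R_n\to\infty$, and $\phi_{0,n}\to\phi_0$ in probability in $\mathcal C^{-\gamma}_{\rm loc}$. Let $\phi_n$ be any solutions of (1.1) in $(0,T]\times B(o,R_n)$, with parameter $\varepsilon_n$ and datum $\phi_{0,n}$. Then $\phi_n\to\Phi(\phi_0)$ in probability in $C((0,T];\mathcal C^\beta_{\rm loc})$.*

(iii) *$\Phi$ defines a Feller Markov semigroup on $\mathcal E$, which commutes with the isometries of $M$ and has an invariant probability measure.*

*Proof.* Uniqueness follows from Theorem 5.1 by letting $R\to\infty$, for $o\in\mathcal Y$ and integer $T$.

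*Step 1.* We construct a solution $v^R$ in $(0,\infty)\times B(o,R)$. Let $\chi\ge0$ be a cutoff equal to $1$ on this ball, and let $(\varepsilon_n)$ be admissible and positive. Consider

$$v_n=e^{-mt}P_t(\chi v_{0,n})+\mathcal I\chi\mathcal F_{\varepsilon_n}(v_n),$$

where $v_{0,n}$ corresponds to $\phi_0$. By (4.2), this equation has a solution on an interval $(0,T_0]$ independent of $n$, and $v_n$ converges in $\|\cdot\|_{(T_0)}$. For fixed $n$ the coefficients are smooth in space and the cubic term has the good sign, so the maximum principle makes $v_n$ global.

By Proposition 4.3(i), on compact subsets of $(0,\infty)\times B(o,R)$ the functions $v_n$ are equicontinuous and bounded in $\mathcal C^\alpha$. A subsequence therefore converges locally uniformly in time in $\mathcal C^{\alpha'}_{\rm loc}$, for some $\alpha'\in(\frac12+\kappa,\alpha)$. By (2.3) its limit $v^R$ is a solution, and it has datum $\phi_0$.

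*Step 2.* By Theorem 5.1, $v^R$ is uniformly Cauchy on $(0,T]\times O$ as $R\to\infty$, for every bounded $O$. Proposition 4.3(ii), with $r$ a small multiple of $\sqrt t$, shows that $\chi v^R$ is Cauchy in $\|\cdot\|_{(T)}$ for every cutoff $\chi$. The limit is the required solution.

*Step 3.* To prove (ii), pass to an admissible subsequence along which the data converge almost surely. Fix a centre $o'$ and a radius $R$. Lemma 4.1(ii) gives solutions $\tilde\phi_n$ in $(0,T]\times B(o',R)$ with data $\phi_{0,n}$, which converge to $\Phi(\phi_0)$. We may assume $T\ge1$, since Theorem 5.1 and its proof apply equally to solutions defined on a shorter interval. That theorem gives

$$|\phi_n-\tilde\phi_n|\le\Sigma_ne^{CT-cR^2/T}\quad\text{on }(0,T]\times B(o',1),$$

with $(\Sigma_n)$ bounded in $L^1$. Let $n\to\infty$ and then $R\to\infty$. The same argument with $\varepsilon_n\equiv0$ is pathwise, and gives the continuity in (i).

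*Step 4.* In (ii) we may take for $\phi_n$ the classical solution on $M$ with the noise $\xi_{\varepsilon_n}$ and the datum multiplied by a cutoff. Hence $\Phi_t(\phi_0)$ depends only on the noise during $[0,t]$. By uniqueness $\Phi$ has the flow property, so it is Markov, and it is Feller by (i). Isometries preserve (1.1), and so by (ii) they preserve the semigroup. By Proposition 4.3(i) and the stationarity of $Z$, $X$ and $N$, the family $(\Phi_t)_{t\ge1}$ is bounded in probability in $\mathcal C^\beta_{\rm loc}$. The Krylov–Bogoliubov argument gives an invariant measure. ∎

**Corollary 6.2.** *Let $m\ge m_0$. Then the invariant measure is unique and is invariant under isometries, and*

$$\mathbb E\sup_{B(o,1)}|\Phi_t(\phi_0)-\Phi_t(\phi_0')|\le Ce^{-t}\qquad\forall\,t\ge5,$$

*uniformly in $o,\phi_0,\phi_0'$. If $F,F'$ are bounded Lipschitz functions of $\langle\phi,f\rangle$ and $\langle\phi,f'\rangle$, where $f,f'$ are test functions supported in $B(o,1)$ and $B(o',1)$, then their covariance under this measure is $O(e^{-d(o,o')/2})$.*

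*Proof.* The estimate is Theorem 5.2. It implies uniqueness, and hence invariance under isometries.

Let $d(o,o')=2R+4$ with $R\ge5$, and approximate the stationary solution as in Theorem 6.1(ii). Compare the approximation at time $R$ with the two solutions which start from $0$ and are driven by $\chi\xi_\varepsilon$ and $\chi'\xi_\varepsilon$. Here $\chi$ equals $1$ on $B(o,R)$ and vanishes outside $B(o,R+1)$, and $\chi'$ is the analogous cutoff at $o'$. These two solutions are independent. By Theorem 5.2, substituting them changes $F$ and $F'$ by $O(e^{-R})$ in $L^1$, uniformly in $\varepsilon$. ∎

## 7. Unbounded curvature

The Gaussian rate in Theorem 5.1 allows us to go beyond bounded geometry. Fix $o\in M$ and put $\langle x\rangle=1+d(o,x)$.

**Theorem 7.1.** *Let $M$ be a complete connected Riemannian 3-manifold such that*

$$\operatorname{inj}(x)\ge c\langle x\rangle^{-1},\qquad|\nabla^j\mathrm{Rm}(x)|\le C_j\langle x\rangle^{2+j}\quad\forall\,j\ge0 .$$

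*Then, for all $m\in\mathbb R$ and $\sigma\in[0,1]$, there is a process $\Phi(\phi_0)$ for which (ii) and (iii) of Theorem 6.1 hold.*

*Proof.* A partition of unity at scale $1/\max(R,\langle x\rangle)$ provides smooth functions $\Omega_R\approx\max(R,\langle x\rangle)$, equal to $R$ on $B(o,R)$, such that $|\nabla^j\Omega_R|\lesssim_j\Omega_R^{1+j}$. In normal coordinates at $x$ dilated by $\Omega_R(x)$, the metric $\Omega_R^2g$ is uniformly elliptic and has bounded derivatives on a ball of fixed size. So, for a large constant $L_0$, the manifolds $M_R=(M,L_0^2\Omega_R^2g)$ satisfy the assumptions of Section 2 uniformly in $R$.

Let $L=L_0R$. For small $\varepsilon$, equation (1.1) in $B(o,R/2)$ is equivalent to (1.1) on the corresponding ball of $M_R$, with the parameters (2.1) and a rescaled noise. For large $R$ the new mass is at most $1$ in modulus. A fixed bounded set $O$ is covered by $O(L^3)$ unit balls of $M_R$, and the concentric balls of radius $LR/4$ lie in $B(o,R/2)$. By Theorem 5.1, two solutions in $(0,T_0]\times B(o,R/2)$ with the same datum therefore differ on $(0,T_0]\times O$ by at most

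$$\Sigma\,L^4\exp\big(CL_0^2R^2T_0-cR^2/16T_0\big),\qquad\mathbb E\Sigma\le C(O).$$

For a small $T_0$, independent of $O$ and $R$, this is at most $\Sigma e^{-R^2}$ for all large $R$.

Let $\phi_n$ be as in Theorem 6.1(ii). Let $\phi_n^R$ be solutions on $M_R$ with the same data in $B(o,R/2)$, cut off outside $B(o,R)$. For fixed $R$, they converge in probability by Theorem 6.1. Letting $R\to\infty$ in the bound above, we see that $\phi_n$ is Cauchy in probability on $(0,T_0]\times O$. Interlacing two sequences shows that the limit depends only on $\phi_0$ and $\xi$. Since $\phi_n(T_0)$ converges in probability in $\mathcal C^\beta_{\rm loc}$, we may restart at $T_0,2T_0,\dots$. This proves (ii).

Restarting at an arbitrary time gives the Markov property. The Feller property follows from (ii) by a diagonal argument, because the data may vary with $n$. Covariance under isometries and tightness follow as in Step 4 above, with Proposition 4.3(i) applied on $M_R$. ∎

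The quadratic rate is optimal when $\sigma=0$. For every $\theta>0$ there are rotationally symmetric Cartan–Hadamard manifolds with curvature comparable to $-\langle x\rangle^{2+\theta}$, and their Brownian motion explodes [11]. Take $m=0$ and $\phi_0=0$. The solution in $B(o,R)$ with boundary value $0$ vanishes. The one with boundary value $1$ dominates the subsolution $\mathbb E_x[e^{-\tau_R};\tau_R\le t]$, where $\tau_R$ is the exit time from the ball. This does not tend to $0$ as $R\to\infty$.

## 8. Future developments

We have not shown that uniqueness fails beyond quadratic curvature growth when $\sigma>0$. There the finite parts of the counterterms grow with the curvature and may affect the answer. It would also be natural to replace the bounds on the derivatives of the curvature by a lower bound on the Ricci tensor and on the volume of unit balls.

Section 5 uses no comparison principle, only independence in time and the local estimates of Section 4. We therefore expect it to apply to vector-valued models and to other coercive subcritical equations. Finally, the classification of the invariant measures on hyperbolic space for $m<m_0$ is not addressed here.
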